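\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\ad}{{\rm ad}\,}
\newcommand{\Sym}{{\rm Sym}}
\newenvironment{stmt}[1]{\par\medskip\noindent{\bf #1}\ \ \itshape}{\par\medskip}
\title{Jannsen's Conjecture for Galois Representations\\ with Distinct Hodge--Tate Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section*{Introduction}

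Let $F$ be a number field, $p$ a prime, and $W$ a continuous $\overline\Q_p$-representation of the absolute Galois group $G_F$. One calls $W$ {\it geometric} if it is finitely ramified and de Rham above $p$, and {\it regular} if its Hodge--Tate weights at each embedding of $F$ are distinct. The cyclotomic character $\epsilon$ is given the weight $-1$, and we put $F_\infty=F(\mu_{p^\infty})$. Following \cite{BGGT}, $W$ is {\it potentially diagonalizable} if at each $v\mid p$, after a finite extension of $F_v$, it lies on the same component of a crystalline lifting ring as a sum of characters. This holds for Fontaine--Laffaille representations, for ordinary potentially crystalline ones, and (for odd $p$) for two-dimensional potentially Barsotti--Tate ones. It passes to duals, tensor products and symmetric powers (\cite[\S1.4]{BGGT}, \cite[Lemma 4.4.1]{GK}).

Let $X/F$ be a smooth projective variety, and $S$ a finite set of places containing those above $p$ and those of bad reduction. Jannsen (\cite{Ja}) conjectured that
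$$
H^2\big(G_{F,S},H^i(X_{\overline F},\Q_p(r))\big)=0\qquad\text{for all } r>i+1.
$$
By duality, this says that certain representations $W$ with positive Hodge--Tate weights have no locally trivial classes in $H^1(F,W)$. It is also the vanishing of Selmer groups that Bloch and Kato (\cite{BK}) predict in this range, where the $L$-values are in general not critical. (Jannsen also conjectured vanishing for $2r<i+1$. That range contains Leopoldt's conjecture and is not considered here.) Our main result is the following.

\begin{stmt}{Theorem A}
Let $F$ be a totally real or CM field, $p$ an odd prime, and $W$ a regular, geometric, potentially diagonalizable representation of $G_F$ which is irreducible on $G_{F_\infty}$. Assume one of the following:
\begin{enumerate}
\item[\rm(i)] all Hodge--Tate weights of $W$ are $\ge2$;
\item[\rm(ii)] all Hodge--Tate weights of $W$ are $\ge1$, $\dim W\ge2$, and $W$ is polarizable and totally odd {\rm(\cite[\S2.1]{BGGT})}.
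\end{enumerate}
Then $H^1(F,W)\to\prod_vH^1(F_v,W)$ is injective.
\end{stmt}

Nothing is assumed about the residual representation, and $W$ need not be ordinary or known to be automorphic. In case (i) it need not be self-dual in any sense. For varieties we deduce:

\begin{stmt}{Theorem B}
Let $F$ be totally real or CM, and $p$ an odd prime.
\begin{enumerate}
\item[\rm(a)] Suppose that $p>i+1$, that $p$ is unramified in $F$, and that $X$ has good reduction above $p$. Then $H^2(G_{F,S},V(r))=0$ for every regular subquotient $V$ of $H^i(X_{\overline F},\overline\Q_p)$ and every $r>i+2$.
\item[\rm(b)] Let $E/F$ be an elliptic curve without complex multiplication, with potentially good reduction above $p$. If $F$ is totally real, Jannsen's conjecture holds for every power $X=E^n$, every $i$ and every $r>i+1$, and
$$
\dim H^1_f\big(F,\Sym^kH^1(E_{\overline F},\Q_p)(r)\big)={\rm ord}_{s=k+1-r}\,L(\Sym^kE,s)
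$$
whenever $r>k+1$. If $F$ is imaginary, the conjecture holds for the powers of $E$ in the range $r>i+2$.
\end{enumerate}
\end{stmt}

For $i=0$ the conjecture is a theorem of Soul\'e (\cite{So}), which we use. For modular forms and CM elliptic curves, Euler systems give the vanishing outside a finite set of twists which they do not determine (\cite{Ka}, \cite{Kin}); see \cite{Ba} for Hecke characters of imaginary quadratic fields. In arbitrary rank, the closest results we know concern adjoint Selmer groups (\cite{NT}, \cite{Th1}, \cite{AHTW}), which are of motivic weight $0$ and lie outside Jannsen's range. Our results do not cover $p=2$, repeated Hodge--Tate weights, or the first twist $r=i+2$ in the absence of a polarization.

Theorem A follows from a purity theorem for reducible representations. Let $F$ be imaginary CM with maximal totally real subfield $F^+$, and let $K/\Q_p$ be finite. Let $\cG_n=(\GL_n\times\GL_1)\rtimes\{1,\jmath\}$ be the group of \cite{CHT}, with its multiplier $\nu$. A {\it polarized representation} is a continuous homomorphism $\rho:G_{F^+}\to\cG_n(K)$ such that $G_F$ is the preimage of the identity component and $\mu=\nu\circ\rho$ is $-1$ on every complex conjugation $c$. Given $\mu$, this amounts to a representation of $G_F$, again written $\rho$, with a perfect symmetric pairing satisfying $\langle gx,cgc\,y\rangle=\mu(g)\langle x,y\rangle$. It need not be semisimple.

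We call $\rho$ {\it separated} if its constituents are absolutely irreducible and pairwise non-isomorphic on $G_{F_\infty}$, except possibly for one pair $\sigma$, $\sigma\otimes\chi$, where $\chi$ is trivial on $G_{F_\infty}$ and $\chi\epsilon^{w}$ has finite order for some integer $w\ge2$.

A {\it thickening} of $\rho$ consists of a $K[[s]]$-subalgebra $\cB\subset M_n(K[[s]])$ containing $s^mM_n(K[[s]])$ for some $m$, and a continuous, finitely ramified homomorphism
$$
\tilde\rho:G_{F^+}\longrightarrow N(\cB)/(1+s\cB)
$$
which reduces to $\rho$ at $s=0$. Here $N(\cB)$ is the group of elements of $\cG_n(K[[s]])$ with constant multiplier whose adjoint action preserves $\cB$. We require:
\begin{enumerate}
\item[(T1)] $\tilde\rho(G_{F_\infty})$ lies in $\cB/s\cB$ and spans it over $K$.
\item[(T2)] At each finite place $v$ of $F^+$, the restriction of $\tilde\rho$ to some open subgroup of the decomposition group lifts to an analytic family of representations over a disc around $s=0$, crystalline if $v\mid p$.
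\end{enumerate}
We fix such local lifts, unramified for almost all $v$. For $v\nmid p$ we write $N_v$ for the conjugacy class of the monodromy operator of the generic member. Fix also an isomorphism $\overline\Q_p\simeq{\mathbb C}$.

\begin{stmt}{Theorem C}
Let $p$ be odd, and let $\rho$ be a regular, geometric, potentially diagonalizable, separated polarized representation which admits a thickening. Then $\rho$ is pure: at almost every place, all eigenvalues of Frobenius have the same absolute value.
\end{stmt}

We sketch the proofs. A non-zero locally trivial class gives an extension whose subobject has larger weight than its quotient. Together with classes in the opposite direction, which exist in abundance, it yields a thickening of an impure $\rho$, contradicting Theorem C. This reverses the method of Ribet as developed in \cite{BC}, where a family through a reducible point produces Selmer classes.

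To prove Theorem C we join $\rho$, after tensoring with an auxiliary representation, to a potentially automorphic representation by a family of representations of a free product of groups. Over a larger field this family becomes a family of Galois representations modulo $p^M$. We then correct it to any precision, using auxiliary primes at which inertia acts by $1+a\cdot{\rm Frob}$. The remaining obstruction lies in the cyclic homology of an order, and so is bounded independently of the field. Patching at these primes carries automorphy along the family.

Several ideas are borrowed. The use of congruences to a precision independent of the base field is due to Thorne (\cite{Th2}), for $\GL(2)$. The correction step adapts the relative lifting method of \cite{FKP}, which builds on work of Ramakrishna. Patching without residual hypotheses goes back to Pan and to \cite{NT}, and the use of ultrafilters for it to Scholze. Section 3 uses Harris's tensor product trick as in \cite{BGGT}, and Lemma 4.5 is a variant of a device used in \cite{Cal}.

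\section{Reductions}

From now on $p$ is odd. The coefficient field $K$ has integers $\cO$, uniformizer $\varpi$ and residue field $\mathbb F$, and is enlarged when necessary. Frobenius elements are arithmetic. Once a multiplier $\mu$ is fixed, we put $U^*=U^{c\vee}\otimes\mu$ for a representation $U$ of $G_F$.

At each stage finitely many Galois representations will be in play, including $\epsilon$. Their joint image is a compact $p$-adic Lie group, so its Frattini subgroup is open. Hence a CM extension of $F$ that is linearly disjoint from a suitable finite extension does not change the images of $G_{F^+}$, $G_F$ and $G_{F_\infty}$. We call such an extension {\it harmless}, and denote it again by $F$. By \cite[Lemma 4.1.2]{CHT} there are solvable harmless extensions for which the extension of $F^+$ has prescribed Galois completions at finitely many finite places. In particular, we can make the places above any given finite set split in $F/F^+$.

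Restriction to an open subgroup is injective on $H^1$ with coefficients in characteristic $0$. So in Theorem A we may assume that $F$ is imaginary, and we may make harmless extensions. We will use three standard facts.

\medskip
\noindent(1.1) {\it Obstructions.} Let $\Gamma=G_{F^+,S}$. Let $H'\to H$ be a surjection whose kernel $D$ is an abelian pro-$p$ group or a finite-dimensional $K$-vector space, and let $r:\Gamma\to H$ be a homomorphism. Suppose given, at each finite $v\in S$, a non-empty set of local lifts of $r$ which is a torsor under the cocycles with class in a subgroup $L_v\subset H^1(F_v^+,D)$. By Poitou--Tate duality, the obstruction to a global lift with restrictions in these sets is a linear form on the dual Selmer group $H^1_{L^\perp}(\Gamma,D^\vee(1))$. It is compatible with passage to quotients of $D$.

\medskip
\noindent(1.2) {\it Soul\'e's theorem} (\cite{So}). For every number field $L$, every character $\kappa$ of finite order and every $k\ge2$, we have $H^2(G_{L,S},\kappa\epsilon^k)=0$. By duality this proves Theorem A when $W$ is a character trivial on $G_{F_\infty}$. We exclude that case from now on.

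\medskip
\noindent(1.3) {\it Euler characteristics.} Let $U\not\simeq K(1)$ be an irreducible geometric representation of $G_F$ with all Hodge--Tate weights $\le-1$. The Greenberg--Wiles formula gives
$\dim H^1_f(F,U)\ge[F^+:\Q]\dim U$.

\medskip
In the next lemma, $S$ is a finite set of finite places of $F^+$, all split in $F$, which contains the places above $p$ and those where any of the data ramify.

\begin{stmt}{Lemma 1.4}
Let $U$ be a polarized representation, $\alpha$ a character of $G_F$, and $\zeta\in H^1(G_{F,S},U\otimes\alpha^{-1})$. Suppose that $\alpha^*\alpha^{-1}\epsilon^k$ has finite order. Consider block upper triangular representations with diagonal $(\alpha^*,U,\alpha)$ whose two extension classes are $\zeta$ and its conjugate dual $\zeta^*$.
\begin{enumerate}
\item[\rm(a)] If $k\le-2$, there is a polarized representation of this shape, unramified outside $S$.
\item[\rm(b)] If $k\ge1$, and a local representation of this shape is given at each $v\in S$, there is a polarized one, unramified outside $S$, whose restrictions are conjugate to the given ones by block unipotent matrices.
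\end{enumerate}
\end{stmt}

\begin{proof}
Polarize $\alpha^*\oplus U\oplus\alpha$ by the hyperbolic pairing on the outer terms. Then $G_{F^+}$ acts on the group of block unipotent matrices. This group is a central extension of ${\rm Ind}_F^{F^+}(U\otimes\alpha^{-1})$ by the corner $\omega={\rm Hom}(\alpha,\alpha^*)$. By Shapiro's lemma $\zeta$ gives a cocycle in the quotient, and we must lift it.

A complex conjugation acts on endomorphisms by minus the adjoint for a symmetric pairing, and the corner is self-adjoint. So $\omega$ is a totally odd character of $G_{F^+}$, equal to $\epsilon^{-k}$ up to finite order. In case (a), $H^2(G_{F^+,S},\omega)=0$ by (1.2). In case (b), the obstruction (1.1), with all $L_v=0$, is a linear form on $H^1(G_{F^+,S},\omega^{-1}\epsilon)$. The character $\omega^{-1}\epsilon$ is totally even, and its $H^0$ and $H^2$ vanish, the latter by (1.2). The Euler characteristic formula then gives $H^1=0$.
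\end{proof}

\begin{stmt}{Lemma 1.5}
Let $\mathfrak a$ be a split finite-dimensional $K$-algebra, and $G\to\mathfrak a^\times$ a group homomorphism. Suppose that the simple $\mathfrak a$-modules are absolutely irreducible and pairwise non-isomorphic over $G$, and that non-split extensions between them remain non-split over $G$. Then $G$ spans $\mathfrak a$.
\end{stmt}

\begin{proof}
Let $\mathfrak r$ be the radical. The span of $G$ is a subalgebra, and it maps onto $\mathfrak a/\mathfrak r$ by the density theorem. If it did not map onto $\mathfrak a/\mathfrak r^2$, it would meet trivially some simple quotient bimodule of $\mathfrak r/\mathfrak r^2$. The non-split extension defined by that bimodule would then split over $G$. Finally, a subalgebra mapping onto $\mathfrak a/\mathfrak r^2$ is all of $\mathfrak a$.
\end{proof}

We will apply this with $G=G_{F_\infty}$. Note that $H^1(F,U)$ injects into $H^1(F_\infty,U)$ when $U$ has no $G_{F_\infty}$-invariants.

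\section{Proof of Theorem A}

In this section we grant Theorem C. Put $d=\dim W$, and suppose that $\xi\in H^1(F,W)$ is non-zero and everywhere locally trivial. In each case we construct an impure $\rho$ satisfying the hypotheses of Theorem C.

\subsection*{The $(1,d,d,1)$-case}

Assume (i), and take $\mu=\epsilon^{-1}$. Choose a character $\alpha$ of finite order that is ramified at a place $v_1\nmid p$ of $F$ and unramified at $v_1^c\ne v_1$, where $W$ is unramified at both. The representations
$$
\alpha^*,\qquad W\alpha,\qquad (W\alpha)^*,\qquad\alpha
$$
are irreducible on $G_{F_\infty}$. They are pairwise non-isomorphic there, by the ramification at $v_1$ and the exclusion made in (1.2). Their Hodge--Tate weights are respectively $1$, $\ge2$, $\le-1$ and $0$. After a harmless extension we have a set $S$ as in Lemma 1.4.

By (1.3) there is a non-zero $u\in H^1_f(F,(W\alpha)^*\alpha^{-1})$. Give $U=W\alpha\oplus(W\alpha)^*$ the hyperbolic pairing, and put $\zeta=(\xi,u)$. As $\xi$ is locally trivial, at each $v\in S$ there is a local representation of the shape in Lemma 1.4: the direct sum of the extension $u$ of $\alpha$ by $(W\alpha)^*$ and the extension $u^*$ of $W\alpha$ by $\alpha^*$. Lemma 1.4(b), with $k=1$, gives a polarized $\rho$ of dimension $n=2d+2$ with these restrictions.

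This $\rho$ is regular, separated and impure. It is potentially crystalline above $p$, because $u\in H^1_f$. It is potentially diagonalizable because its graded pieces are (\cite[\S1.4]{BGGT}). It remains to thicken it.

Let $\fp\subset M_n(K)$ be the algebra of endomorphisms preserving the subspaces $\alpha^*$, $\alpha^*\oplus W\alpha$ and $\alpha^*\oplus(W\alpha)^*$. It contains $\rho(G_F)$. The non-split extensions between its simple modules correspond to $\xi,u,\xi^*,u^*$. So $\rho(G_{F_\infty})$ spans $\fp$, by Lemma 1.5.

Since $\rho$ is regular, Sen's theorem shows that every open subgroup of $G_F$ contains elements with distinct eigenvalues. So there are infinitely many places $v\notin S$ of $F^+$, split in $F$, whose Frobenius $\phi_v$ has distinct eigenvalues on $\rho$ and satisfies $\alpha\alpha^c(\phi_v)=1$. For such a place, $\alpha(\phi_v)=q_v\alpha^*(\phi_v)$. Let $E_v$ be a rank one endomorphism which sends the $\alpha^*(\phi_v)$-eigenline to the $\alpha(\phi_v)$-eigenline and kills the other eigenlines. Then
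$$
\rho(\phi_v)E_v\rho(\phi_v)^{-1}=q_vE_v,\qquad E_v^2=0,\qquad \fp E_v\fp=M_n(K).
$$
The last equality holds because the image of $E_v$ generates $\rho$ over $\fp$, and dually.

Let $\tau_v$ generate tame inertia at $v$. Let $L_v\subset H^1(F_v^+,\ad\rho)$ consist of the classes $z$ with $z(\tau_v)\in KE_v$. It contains the unramified classes with codimension one. For a finite set $T$ of such places, impose the condition $0$ at $S$ and $L_v$ at $T$. The Greenberg--Wiles formula shows that the resulting Selmer group has dimension at least $|T|$ minus a constant. So for large $T$ it contains a cocycle $z$ that is ramified at some $v\in T$. Put
$$
\cB=\fp+sM_n(K[[s]]),\qquad\tilde\rho=(1+sz)\rho .
$$

The span of $\tilde\rho(G_{F_\infty})$ in $\cB/s\cB=\fp\oplus s(M_n(K)/\fp)$ is a subalgebra mapping onto $\fp$. It contains $sE_v$, since $\tau_v\in G_{F_\infty}$. This proves (T1).

At places of $S$, $\tilde\rho$ is conjugate to a constant family. At $v\in T$, after changing $z$ by a coboundary, $z(\phi_v)$ commutes with $\rho(\phi_v)$. It then lies in $K[\rho(\phi_v)]\subset\fp$. So modulo $1+s\cB$, the restriction of $\tilde\rho$ is conjugate to the family $\phi_v\mapsto\rho(\phi_v)$, $\tau_v\mapsto1+sz(\tau_v)$. At all other places $\tilde\rho$ is unramified. This proves (T2), and Theorem C gives a contradiction.

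\subsection*{The $(1,d,1)$-case}

Assume (ii). Then $W$ is polarized, with a multiplier $\mu$ equal to $\epsilon^{-w}$ up to finite order. Its Hodge--Tate weights lie in $[1,w-1]$, so $w\ge2$. After a harmless extension with large local degrees, we have a set $S$ as in Lemma 1.4 with
$$
|S|\le[F^+:\Q].\leqno(2.1)
$$

Put $\rho^0=\mu\oplus W\oplus1$, with the blocks numbered $1,2,3$. Lemma 1.4(b), with $\alpha=1$ and $\zeta=\xi$, gives an upper triangular polarized representation $\rho=n^+\rho^0$. Its restriction at $v\in S$ is $h_v\rho^0h_v^{-1}$, with $h_v$ upper unipotent. This $\rho$ is regular, potentially diagonalizable, separated and impure.

Let $u\in H^1_f(F,W\mu^{-1})$. Lemma 1.4(a), with $\alpha=\mu$, gives a lower triangular polarized representation $\rho^-=n^-\rho^0$ with classes $u,u^*$. Above $p$, it is an extension of a potentially crystalline representation with positive weights by the trivial one, so it is de Rham (\cite[\S3]{BK}). Its monodromy operator can only map block $1$ to block $3$, and it vanishes because $w\ne1$. So $\rho^-$ is potentially crystalline.

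Let $\cB_1$ be the algebra of matrices over $K[[s]]$ whose block $(a,b)$ is divisible by $s^{a-b}$ for $a>b$. Put $\lambda={\rm diag}(s^{-1},1_d,s)$ and
$$
\tilde\rho=n^+\cdot\lambda n^-\lambda^{-1}\cdot\rho^0 .\leqno(2.2)
$$
Upper and lower block unipotent elements of $\cB_1$ commute modulo $s\cB_1$. Hence (2.2) is a homomorphism modulo $1+s\cB_1$, and at $v\in S$ it is lifted by the family
$$
h_v\,\lambda\rho^-\lambda^{-1}\,h_v^{-1},\leqno(2.3)
$$
which is potentially crystalline if $v\mid p$.

If $\mu$ is non-trivial on $G_{F_\infty}$, take $\cB=\cB_1$ and any $u\ne0$.

Otherwise, let $\cB\subset\cB_1$ be defined by $x_{11}\equiv x_{33}\pmod s$. The quotient $(1+s\cB_1)/(1+s\cB)$ is the trivial $G_{F^+}$-module $K$. By (1.1), the obstruction to lifting (2.2) modulo $1+s\cB$, with the local lifts (2.3), is a linear form on $H^1(G_{F^+,S},K(1))$. This space has dimension $[F^+:\Q]+|S|-1$. The obstruction is computed modulo $s^2$. There (2.2) and (2.3) depend affinely on the cocycle $u$, and for $u=0$ they both equal $\rho$. So if we choose cocycles linearly in their classes, the obstruction is linear in $u$. By (1.3), (2.1) and $d\ge2$, it vanishes for some $u\ne0$. We take this $u$ and the resulting lift $\tilde\rho$.

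In both situations (T2) holds. The radical of $\cB/s\cB$ modulo its square consists of the four blocks next to the diagonal, which carry the classes $\xi,u,\xi^*,u^*$. These are non-zero on $G_{F_\infty}$. When $\mu$ is trivial on $G_{F_\infty}$, the classes $\xi,u\in H^1(F_\infty,W)$ are also linearly independent, because ${\rm Gal}(F_\infty/F)$ acts on them by different characters. The same holds for $\xi^*,u^*$. So Lemma 1.5 gives (T1), and Theorem C again gives a contradiction. This proves Theorem A. \qed

\section{An automorphic companion}

For $v\mid p$, write $r\approx r'$ if, after a finite extension of $F_v$, the two representations lie on the same component of a crystalline lifting ring. This is an equivalence relation which does not depend on lattices and respects tensor products (\cite[\S1.4]{BGGT}). We reduce Theorem C to the following statement, which is proved in sections 4 and 5.

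\begin{stmt}{Proposition D}
Let $r_0$ be a separated polarized representation with a thickening $(\cB,\tilde r_0)$. Let $r_1$ be a polarized representation with the same dimension and multiplier, such that:
\begin{enumerate}
\item[\rm(D1)] $r_1$ lies in a regular, pure, totally odd, polarized weakly compatible system;
\item[\rm(D2)] $r_1(G_{F_\infty})$ is absolutely irreducible, and its elements with distinct eigenvalues are dense in it;
\item[\rm(D3)] $r_0$ and $r_1$ have the same semisimplified reduction on $G_F$;
\item[\rm(D4)] $r_0\approx r_1$ at every $v\mid p$, and $r_1$ has monodromy $N_v$ at every finite $v\nmid p$.
\end{enumerate}
Then $r_0$ is pure.
\end{stmt}

We write $r(\Pi)$ for the Galois representation of a regular algebraic, conjugate self-dual cuspidal representation $\Pi$. It satisfies local-global compatibility, including monodromy, and is pure at every finite place (\cite{Car}).

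\begin{stmt}{Lemma 3.1}
Let $\Pi$ be such a representation of $\GL_n({\mathbb A}_F)$, of weight $0$ and a twist of Steinberg at every $v\mid p$. Let $b\ge1$. After a harmless extension there is another such cuspidal representation $\Pi'$, of some regular weight, for which $r(\Pi')$:
\begin{enumerate}
\item[\rm(a)] has the same semisimplified reduction as $r(\Pi)$, and the same monodromy at every $v\nmid p$;
\item[\rm(b)] is potentially diagonalizable, with Hodge--Tate weights more than $b$ apart;
\item[\rm(c)] has $\SL_n$ in the Zariski closure of its image.
\end{enumerate}
\end{stmt}

\begin{proof}
The representation $r(\Pi)$ is semisimple and has regular nilpotent monodromy above $p$. So it is irreducible on every open subgroup.

We use Hida theory in the form given in \cite{Ge}. Being Steinberg of weight $0$, $\Pi$ is ordinary. After a solvable harmless extension it descends to a definite unitary group. It then lies on an irreducible component of the ordinary Hecke algebra, which is finite and surjective over a component of weight space. Points of this component over dominant algebraic weights are classical. Their Galois representations are ordinary, unramified outside a fixed finite set $S$, and have the same semisimplified reduction.

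Let $L$ be the compositum of the finitely many extensions of $F$ of degree $\le n$ that are unramified outside $S$. Irreducibility on $G_L$ holds in a Zariski neighbourhood of $\Pi$. In a smaller neighbourhood the monodromy at each $v\nmid p$ is constant. Indeed, a pure local representation lies on only one component of its lifting ring, and has the generic monodromy of that component (\cite[Lemmas 1.3.2, 1.3.4]{BGGT}).

Up to conjugacy, $\SL_n$ has finitely many proper connected irreducible subgroups, each of rank $<n-1$. Their maximal tori, with the scalars, lie in finitely many hyperplanes of the space of weights. Choose $\Pi'$ in the above neighbourhood with Hodge--Tate weights more than $b$ apart and off these hyperplanes. It is cuspidal, since $r(\Pi')$ is irreducible. An ordinary representation with weights at least $2$ apart is potentially crystalline, which gives (b).

By regularity, the identity component of the Zariski closure of the image acts without multiplicities. The group $G_L$ preserves each of its irreducible summands, so there is only one. Sen's theorem and the choice of weights now give (c).
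\end{proof}

\begin{stmt}{Lemma 3.2}
Let $\rho$ be as in Theorem C, of dimension $n\ge2$. After a harmless extension there are polarized representations $Z$ and $r_1$ such that $r_0=\rho\otimes Z$, the thickening $(\cB\otimes{\rm End}\,Z,\ \tilde\rho\otimes Z)$ and $r_1$ satisfy the hypotheses of Proposition D.
\end{stmt}

\begin{proof}
{\it Matching the monodromy.} Take a large prime $\ell\ne p$. Let $\bar r$ be the $(n-1)$st symmetric power of the mod $\ell$ cohomology of an elliptic curve over $\Q$ without complex multiplication. It is polarized and absolutely irreducible on $G_{F(\mu_\ell)}$. After a harmless extension preserving this, and keeping $\mu_\ell\not\subset F$, we may assume the following. All places that divide $p\ell$, or at which $\bar r$ or the local lift of $\tilde\rho$ ramifies, are split in $F/F^+$. At these places $\bar r$ and the mod $\ell$ cyclotomic character are trivial.

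Prescribe $\ell$-adic local lifts of $\bar r$ as follows: $\bigoplus_{i=0}^{n-1}\epsilon_\ell^{-i}$ above $\ell$; a Steinberg lift above $p$; and a pure, unipotently ramified lift with monodromy $N_v$ at the other places just listed. For $\ell\ge2(n+1)$, Theorem 4.3.1 of \cite{BGGT} gives a polarized lift of $\bar r$ on the same local components, unramified elsewhere. By Theorem 4.5.1 there, it becomes automorphic over a harmless extension. Being pure, it has the prescribed monodromy.

Lemma 3.1 now gives a $p$-adic representation $Y$ with monodromy $N_v$ at every $v\nmid p$. We take $b$ larger than the spread of the Hodge--Tate weights of $\rho$.

\smallskip
{\it Matching the components above $p$.} After a harmless extension, at each $v\mid p$ we have $\rho\approx\bigoplus_i\chi_{v,i}$ and $Y\approx\bigoplus_i\chi'_{v,i}$, for crystalline characters of $G_{F_v}$. Make a further harmless extension, of degree at least $n$, in which these places split completely.

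Choose a totally real cyclic extension $F_1^+/F^+$ of degree $n$ in which the places above $p$ split completely. Require it to be totally ramified at an auxiliary place where everything so far is unramified. Put $F_1=FF_1^+$. By \cite[Lemma A.2.5]{BGGT} there are algebraic characters $\psi,\psi'$ of $G_{F_1}$ with the following properties. The products $\psi\psi^c$ and $\psi'\psi'^c$ are the multipliers of $\rho$ and $Y$. At the $n$ places above $v\mid p$, the weights of $\psi$ and $\psi'$ are those of the $\chi_{v,i}$ and the $\chi'_{v,i}$, in any order we like. (We choose one $v$ from each conjugate pair.) So $I={\rm Ind}\,\psi$ and $I'={\rm Ind}\,\psi'$ are polarized, with $I\approx\rho$ and $I'\approx Y$ above $p$.

We impose two more conditions. First, $\psi'$ is ramified at exactly one of the $n$ places above a second auxiliary place of $F$, completely split in $F_1/F^+$. The inertia groups at the two auxiliary places then lie in $G_{F_\infty}$, are killed by $\tilde\rho$, and together act irreducibly on $I'$.

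Second, at $n$ places lying over one place of the previous field, we order the weights of $\psi$ in ways that differ by the identity and the transpositions $(1\,i)$. Let $\gamma$ generate ${\rm Gal}(F_1/F)$. If $\prod_i(\psi^{\gamma^i})^{a_i}$ has finite order on $G_{F_1F_\infty}$, its Hodge--Tate weights are all equal, and this forces all $a_i$ to be equal. So the Zariski closure of $I(G_{F_\infty})$ is an irreducible monomial group containing the diagonal torus of $\SL_n$. Each of its components therefore has elements with distinct eigenvalues.

\smallskip
{\it Matching the reductions.} Let $L/F^+$ be a finite Galois extension that contains $F(\mu_p)$ and splits the reductions of $\rho\otimes I'$ and $I\otimes Y$. Let $P$ be a free ${\mathbb F}[{\rm Gal}(L/F^+)]$-module of large rank, and put $n'=2\dim P$. Then $P\oplus P^\vee\bar\epsilon^{1-n'}$ is symplectic with multiplier $\bar\epsilon^{1-n'}$.

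Theorem 3.1.2 of \cite{BGGT} applies to any such mod $p$ representation, irreducible or not. It shows that, over a totally real extension disjoint from any given field, the representation comes from a polarized cuspidal representation of weight $0$. The one constructed in its proof is a twist of Steinberg above $p$; this is how its ordinarity is obtained there. Base change it to the CM field, twist it to be conjugate self-dual, and apply Lemma 3.1 with $b$ large. We obtain $Y'$ of dimension $n'$, whose semisimplified reduction is a twist of that of a free module. Put
$$
Z=I'\otimes Y',\qquad r_1=I\otimes Y\otimes Y'.
$$

\smallskip
{\it Verification.} Conditions (D1) and (D4), and the equality of multipliers, hold by construction. The tensor product of a module with a free module depends only on the dimension of the former, which gives (D3).

Since $n'$ is large, Goursat's lemma shows that the Zariski closure of the joint image of $G_{F_\infty}$ contains $\SL(Y')$ acting trivially on all the other representations. Its image in $\GL(I)\times\GL(Y)\times\GL(Y')$ contains $1\times\SL_n\times\SL_{n'}$. So $r_1$ is irreducible on $G_{F_\infty}$, and every component has elements with distinct eigenvalues on $r_1$. This gives (D2).

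Finally, the kernel of $\tilde\rho$ in this Zariski closure acts irreducibly on $Z$. So the span of $(\tilde\rho\otimes Z)(G_{F_\infty})$ contains $1\otimes{\rm End}\,Z$, and hence equals $(\cB/s\cB)\otimes{\rm End}\,Z$. This gives (T1), and it shows that $\rho\otimes Z$ is separated. Condition (T2) is clear.
\end{proof}

Purity of $\rho\otimes Z$ over a finite extension implies that of $\rho$, and the case $n=1$ is trivial. So Theorem C follows from Proposition D.

\section{A family joining $r_0$ to $r_1$}

Let $n$ now be the dimension of $r_0$ and $r_1$. After twisting by an algebraic Hecke character, we may assume that their multiplier is $\mu=\epsilon^{1-n}\delta_{F/F^+}^n$.

\begin{stmt}{Lemma 4.1}
After conjugation, $r_0$ and $r_1$ take values in $\cG_n(\cO)$ and have the same reduction $\bar r$.
\end{stmt}

\begin{proof}
Take a stable lattice $L$, maximal subject to $L\subset L^\vee$. Then $\varpi L^\vee\subset L$, and $L+\varpi^{1/2}L^\vee$ is self-dual. In its reduction, take a composition series of a maximal isotropic submodule, together with the orthogonal complements. This self-dual flag has semisimple graded pieces. Lift it to a self-dual grading of the lattice, and rescale the pieces by small fractional powers of $\varpi$. We obtain a stable self-dual lattice with semisimple reduction.

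By (D3) the two reductions are now isomorphic modules. Their pairings differ by a self-adjoint automorphism. As $p$ is odd, this has a square root which is a polynomial in it. So the two reductions are isometric.
\end{proof}

\begin{stmt}{Lemma 4.2}
After a harmless extension and a rescaling of $s$, there is a finite set $S$ of places of $F^+$, split in $F$ and containing those above $p$, outside which $\tilde r_0$ and $r_1$ are unramified, with the following property. For each $v\in S$ there is a geometrically integral component $R_v$ of the lifting ring of $\bar r|_{G_v}$ (the crystalline one if $v\mid p$), with maps $R_v\to\cO[[s]]$ and $R_v\to\cO$ which classify a lift of $\tilde r_0|_{G_v}$ and $r_1|_{G_v}$ respectively.
\end{stmt}

\begin{proof}
It is enough to treat each place after a finite extension of the local field. For $v\mid p$, the crystalline lifting ring has smooth generic fibre (\cite{Ki}). So the lift in (T2) lies on the unique component through $r_0$, and this component contains $r_1$ by (D4).

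For $v\nmid p$, a representation is given on a small open subgroup by exponentiating a pair of matrices $(D,N)$ with $[D,N]=N$. The pairs with $N$ in the class $N_v$ form an affine bundle over that class, so their closure is irreducible. By (D4) it contains both the family in (T2) and the point $r_1$. Choose a connected affinoid in its normalization containing this point and a small disc of the family. On a small enough open subgroup, exponentiation gives a residually trivial representation over this affinoid. The affinoid is irreducible, so it maps to one component of the lifting ring.
\end{proof}

Let $\cL$ be the image of $G_{F^+}$ under $(\tilde r_0,r_1,\epsilon)$. Let $\Phi$ be the free profinite product of the decomposition groups at the places in $S$, the decomposition groups at the real places, and finitely many copies of $\widehat\Z$. Map $\Phi$ onto $\cL$, in the natural way on the decomposition groups. Let $\Phi_1$ be the kernel, and let $\Phi_\infty$ be the preimage of the image of $G_{F_\infty}$.

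The ring $\cR=(\widehat\bigotimes_{v\in S}R_v)[[s,t]]$ is a domain (\cite[Lemma 3.3]{BGHT}). Lemma 4.2 gives two $\cO[[s]]$-linear maps $\lambda_0,\lambda_1:\cR\to\cO[[s]]$, where we set $\lambda_0(t)=0$ and $\lambda_1(t)=\varpi$. Reduce the first modulo $s^{m+1}$ and the second modulo $s-\varpi$. This gives a surjection
$$
\cR\longrightarrow\cO[s]/(s^{m+1})\times_{\mathbb F}\cO ,
$$
whose kernel we call $J$. With $\beta=s(s-\varpi)$, we have $(\cR/J)[1/p]=K[s]/(s^m\beta)$.

There is a homomorphism $r:\Phi\to\cG_n(\cR)$, with multiplier $\mu$, which modulo $J$ consists of a lift of $\tilde r_0$ and of $r_1$. On $G_v$, $v\in S$, take the universal lift $r_v$. For each of the other free factors, lift the value of $\tilde r_0$ on a generator modulo $s^{m+1}$, rescaling $s$ beforehand so that these finitely many lifts are integral. Pair it with the value of $r_1$, and lift to $\cR$. At a real place the lifts can be taken to be involutions, because $1+s\cB$ is uniquely $2$-divisible and the involutions in question correspond to symmetric matrices.

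\begin{stmt}{Lemma 4.3}
There is a complete Noetherian local $\cR$-algebra $A$, which is a domain with residue field $\mathbb F$, and there are $\cO$-algebra maps $x_0,x_1:A\to\cO$ with $x_0(s)=0$ and $x_1(s)=\varpi$, such that the following hold. Put $B=A[1/p]$, and let $\fc\subset M_n(A)$ be the $A$-span of $r(\Phi_\infty)$.
\begin{enumerate}
\item[\rm(a)] $JB=s^m\beta B$. In particular, $x_i$ specializes $r$ to $r_i$.
\item[\rm(b)] $s^mM_n(B)\subset\fc[1/p]$.
\item[\rm(c)] The image of $\cR$ in $A/p^j$ is finite for every $j$.
\end{enumerate}
\end{stmt}

\begin{proof}
Let $B_0=\cR[1/p][J/s^m\beta]$, inside the fraction field of $\cR$. The maps $\lambda_0$ and $\lambda_1$ extend to maps from $B_0$ to $K[[s]]$ and $K[[s-\varpi]]$. These give points $x_0,x_1:B_0\to K$.

The inclusion (b), for $B_0$, holds locally at $x_1$ by (D2) and Nakayama's lemma. It holds locally at $x_0$ by Nakayama's lemma, because by (T1) it holds modulo $s^{m+1}$. So it holds over $B_1=B_0[1/\eta]$ for some $\eta$ which vanishes at neither point.

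The rigid generic fibre of $\cR$ is irreducible (\cite[Theorem 2.3.1]{Co}). The analytic space $\mathcal X$ attached to $B_1$ shares a dense Zariski open subset with it, so is irreducible too. Let $t_i$ generate the maximal ideal of $\cR$, and let $y_j$ generate $B_1$ over $\cR[1/p]$. Then $\mathcal X$ is the increasing union of the subspaces
$$
\mathcal X_k=\{|t_i|^k<|p|,\ |p^ky_j|<1\}.
$$
Each $\mathcal X_k$ is the generic fibre of a quotient of a power series ring over $\cR$, whose variables map to $t_i^k/p$ and $p^ky_j$. The normalization of $\mathcal X$ is connected, so any two of its points are joined by a finite chain of connected affinoids. Hence for large $k$ the points $x_0,x_1$ lie on one irreducible component of $\mathcal X_k$. Let $A$ be the corresponding domain. Property (c) holds since $t_i^k\in pA$.
\end{proof}

From now on $r$ takes values in $\cG_n(A)$. Put
$$
\fn=\beta\,\fc[1/p]\cap M_n(A),\qquad\cK_j=1+p^j\fn,\qquad\cH=r(\Phi)\cK_0 .
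$$
Since $\Phi_\infty$ is normal in $\Phi$, the algebra $\fc$ and the module $\fn$ are stable under the adjoint action. So the $\cK_j$ are normal subgroups of $\cH$, and they are killed by $x_0$ and $x_1$. We have $\fn\cap p^jM_n(A)=p^j\fn$, and a power of $p$ kills $\fn/\beta\fc$.

For $g\in\Phi_1$, the element $r(g)-1$ lies in $s\cB$ modulo $s^{m+1}$, and it vanishes modulo $s-\varpi$. By (T1) and Lemma 4.3, it follows that
$$
r(\Phi_1)\subset\cK_0 .
$$

The next lemma provides the constant that does not depend on the field. Let $D=\fn^\vee(1)$ be the twisted Pontryagin dual of $\fn$. It is a divisible group.

\begin{stmt}{Lemma 4.4}
There is an integer $C\ge1$ with $p^CD^\Phi=0$ and the following property. Let $\Gamma$ be a profinite group mapping onto $\Phi$, and $\Gamma_\infty$ the preimage of $\Phi_\infty$. Let $y:\Gamma\to D$ be a continuous cocycle such that $y(g)$ kills $A\beta r(g)$ for every $g\in\Gamma_\infty$. Then $p^Cy$ is a coboundary.
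\end{stmt}

\begin{proof}
At the cost of a fixed power of $p$, we may replace $\fn$ by $\beta\fc\simeq\fc$. Then $D={\rm Hom}_A(\fc,A^\vee)(1)$, where $A^\vee$ is an injective $A$-module. Consider the cyclic homology of $\fc$ over $A$:
$$
HC_0=\fc/[\fc,\fc],\qquad
HC_1=\ker\Big(\frac{\Lambda^2_A\fc}{\langle ab\wedge c+bc\wedge a+ca\wedge b\rangle}\xrightarrow{\ [\ ,\ ]\ }\fc\Big).
$$
These are finite $A$-modules whose formation commutes with localization. Inner automorphisms act trivially on them. For a matrix algebra, $HC_0$ is the base ring and $HC_1=0$ (\cite[Chapters 2 and 4]{Lo}).

Choose $g_0\in\Phi$ lying over $G_F$, with $\epsilon(g_0)$ of infinite order. If $r_0$ has an exceptional pair of constituents, require also that $\chi(g_0)=\epsilon(g_0)^{-w}$. We claim that $g_0-\epsilon(g_0)$ is bijective on $HC_0[1/p]$ and on $HC_1[1/p]$.

We check this at each maximal ideal of $B$. Where $s\ne0$, the algebra $\fc[1/p]$ is a matrix algebra and the claim is clear. Where $s=0$, the specialization of $r$ is $r_0$, by Lemma 4.3(a). Since $r_0$ is separated, the density theorem gives a unit $u$ of the localized algebra such that $u^{-1}r(g_0)$ specializes to a matrix with eigenvalues in $\{1,\epsilon(g_0)^{-w}\}$. Conjugation by $u^{-1}r(g_0)$ acts as $g_0$ on cyclic homology. Its eigenvalues on the fibres of $\fc$ and $\Lambda^2\fc$ are powers of $\epsilon(g_0)^w$. As $w\ge2$, none of them is $\epsilon(g_0)$. This proves the claim.

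So for some $a$, the operator $g_0-\epsilon(g_0)$ divides $p^a$ in the ring $A[g_0]$ acting on $HC_0\oplus HC_1$. Now $D^{\Gamma_\infty}=HC_0^\vee(1)$, so $p^a$ kills $D^\Phi$. The quotient $\Gamma/\Gamma_\infty$ is abelian, so $g_0$ acts trivially on $H^1(\Gamma/\Gamma_\infty,D^{\Gamma_\infty})$. Hence $p^a$ kills this group too.

For $x\in\fc$ and $g\in\Gamma_\infty$, put $\varphi(x,g)=y(g)(gx)\in A^\vee$, where we write $g$ for $r(g)$ inside $\fc$. The cocycle relation becomes
$$
\varphi(x,gh)=\varphi(hx,g)+\varphi(xg,h).
$$
By hypothesis $\varphi(1,g)=0$ for all $g$. Taking $x=1$ gives $\varphi(h,g)=-\varphi(g,h)$. As $\Gamma_\infty$ spans $\fc$, it follows that $\varphi$ extends to an alternating $A$-bilinear form on $\fc$, which kills the relations defining $HC_1$. The coboundary of $f\in D$ corresponds to the form $f([x,x'])$.

Lift $g_0$ to $\Gamma$. The identity $y(g_0gg_0^{-1})=g_0y(g)+(1-g_0gg_0^{-1})y(g_0)$ shows that $\varphi\circ g_0=\epsilon(g_0)\varphi$ on $HC_1$. Hence $p^a\varphi$ vanishes on $HC_1$. As $A^\vee$ is injective, $p^a\varphi(x,x')=f([x,x'])$ for some $f\in D$. So $p^ay$ is a coboundary on $\Gamma_\infty$, and by inflation-restriction $p^{2a}y$ is a coboundary on $\Gamma$.
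\end{proof}

Put $e=2C+1$ and $M=C+e$. Let $\Phi_2$ be the kernel of $r\bmod p^M$ on $\Phi_1$. Then $\Phi_1/\Phi_2$ is finite by Lemma 4.3(c), and $r(\Phi_2)\subset\cK_M$. Only now do we choose the field.

\begin{stmt}{Lemma 4.5}
After a harmless extension, $G_{F^+}\to\cL$ lifts to a surjection $\theta:G_{F^+}\to\Phi/\Phi_2$ which is unramified outside the places above $S$. At a place above $v\in S$, it is conjugate to the restriction of the tautological map $G_v\to\Phi/\Phi_2$.
\end{stmt}

\begin{proof}
Choose an open normal subgroup of $\Phi/\Phi_2$ that lies in the Frattini subgroup and meets $H_0=\Phi_1/\Phi_2$ trivially. Let $H$ be the quotient. Then $\Phi/\Phi_2=H\times_{H/H_0}\cL$, so it suffices to solve the same problem for $H\to H/H_0$.

Let $\Omega$ be the open set on which $H$ acts freely in a faithful linear representation over $F^+$. Twist $\Omega/H_0$ by $G_{F^+}\to H/H_0$. The result is a smooth, geometrically connected variety. Its points over an extension $L$ of $F^+$ give lifts $G_L\to H$. By Hilbert's Theorem 90 every lift arises in this way, and over a local field nearby points give $H_0$-conjugate lifts.

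We have local lifts at the places of $S$ and at the real places. For each $h\in H$, choose also a further place at which there is an unramified lift with Frobenius $h$. By Moret-Bailly's theorem (\cite{MB}), there is a point over a finite extension in which all these places split completely, inducing the chosen local lifts. This extension is totally real. The resulting lift meets every conjugacy class of $H$, so it is surjective. A further extension, harmless for $\theta$ and with suitable completions, removes the ramification outside $S$.
\end{proof}

By \cite[Theorem 2.1]{PT}, a compatible system as in (D1) becomes a sum of automorphic ones over a CM extension disjoint from any given field. So after a further extension, harmless for $\theta$, we have $r_1=r(\Pi_1)$, where $\Pi_1$ is cuspidal by (D2). We may also assume that $[F^+:\Q]$ is even. The field $F$ is now fixed, and $S$ denotes the set of places above the former $S$. The maps $\theta$ and $r$ give a homomorphism
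$$
r_M:G_{F^+,S}\longrightarrow\cH/\cK_M .
$$

\begin{stmt}{Lemma 4.6}
There are $g_1,\dots,g_h\in G_{F_\infty}$, each with distinct eigenvalues on $r_1$, such that the following holds for every $k\ge M$. There are
\begin{itemize}
\item a set $Q_k=\{v_1,\dots,v_h\}$ of places of $F^+$, split in $F$ and avoiding any given finite set, with $q_{v_i}\equiv1\pmod{p^{2k}}$, with Frobenius lifts $\phi_i$ and tame generators $\tau_i$,
\item elements $b_1,\dots,b_h\in\beta A$,
\item a homomorphism $r^{(k)}:G_{F^+,S\cup Q_k}\to\cG_n(A/p^k)$ with multiplier $\mu$,
\end{itemize}
with these properties modulo $p^k$:
\begin{enumerate}
\item[\rm(a)] $x_0$ and $x_1$ specialize $r^{(k)}$ to $r_0$ and $r_1$, and $r_1(\phi_i)=r_1(g_i)$;
\item[\rm(b)] at each place of $S$, $r^{(k)}$ is conjugate to the restriction of the corresponding $r_v$;
\item[\rm(c)] $r^{(k)}(\tau_i)=1+pb_i\,r^{(k)}(\phi_i)$.
\end{enumerate}
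\end{stmt}

\begin{proof}
Through $r_M$, the group $G_{F^+,S}$ acts on $\fn/p^e$ by a finite quotient. Hence all cocycles $G_{F^+,S}\to D[p^e]$ factor through a single finite quotient $\bar\Gamma$, and we may assume that $r_M\bmod p^e$ does so too. By (D2), we can choose $g_1,\dots,g_h\in G_{F_\infty}$, with distinct eigenvalues on $r_1$, which represent all elements of the image of $G_{F_\infty}$ in $\bar\Gamma$.

Given $k$, use Chebotarev's theorem to choose $v_i$ such that $\phi_i$ agrees with $g_i$ in $\bar\Gamma$, and also under $r_M$ and $\epsilon$ modulo $p^{2k}$. Replace $\cH$, $\cK_j$ and $\fn$ by their images modulo $p^{2k}$. Then $\beta\phi\in\fn$ for every $\phi\in\cH$ that is congruent to $r_M(\phi_i)$ modulo $\cK_0$.

Call a homomorphism $r':G_{F^+,S\cup Q_k}\to\cH/\cK_j$ a {\it solution of level $j$} if it agrees with $r_M$ modulo $\cK_e$, is $\cH$-conjugate to $r_v$ at the places of $S$, and satisfies
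$$
r'(\tau_i)=1+a_i\beta\,r'(\phi_i)\qquad\text{with } a_i\in p^eA .
$$
Thus $r_M$ is a solution of level $M$, and we want one of level $k$.

Let $r'$ have level $j$, with $M\le j<k$. We consider the lifts of $r'\bmod\cK_{j-C}$ to $\cH/\cK_{j-C+l}$, for $l\le e$. The kernel is $\fn/p^l$, with the action given by $r_M$.

At a place of $S$, we allow the $\cK_{j-C}$-conjugates of the given conjugate of $r_v$. This corresponds to $L_v=0$ in (1.1). At $v_i$, we allow $\phi_i$ to map to any lift $\phi$, and $\tau_i$ to map to $1+a\beta\phi$ with $a\equiv a_i\pmod{p^{j-C}}$. Such a pair commutes, so it defines a local lift, by the congruence on $q_{v_i}$. These lifts form a torsor under the cocycles $z$ with $z(\tau_i)\in A\beta r_M(\phi_i)$.

The dual Selmer group $H_l$ therefore consists of the classes of cocycles $y:G_{F^+,S}\to D[p^l]$ such that $y(\phi_i)$ kills $A\beta r_M(\phi_i)$ for all $i$. Coboundaries of elements of $D[p^e]$ satisfy this condition. By (1.1) we get an obstruction, which is a linear form on $H_e$. It vanishes on the image of $H_C$, because $r'$ is a lift with $l=C$. To obtain a solution of level $j+1$, it suffices to show that $H_{C+1}$ and $H_C$ have the same image in $H_e$.

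Let $y$ represent a class in $H_{C+1}$. By the choice of the $g_i$, its pullback to $G_{F^+,S}\times_{\Phi/\Phi_2}\Phi$ satisfies the hypothesis of Lemma 4.4. So $p^Cy=df$ for some $f\in D$. Then $pf$ is invariant, so $p^{C+1}f=0$. Write $f=p^Cf'$ with $f'\in D[p^e]$. The cocycle $y-df'$ takes values in $D[p^C]$ and defines a class in $H_C$, as required.
\end{proof}

\section{Patching; End of Proof of Theorem C}

The extension $F/F^+$ is unramified at all finite places, and $[F^+:\Q]$ is even. So $\Pi_1$ descends to a unitary group over $F^+$ that is compact at infinity and quasi-split at all finite places (\cite{La}). Choose a level $U$ for the descent which is hyperspecial above $p$ and outside $S\cup\{v_0\}$. Here $v_0$ is a further split place, at which $U$ is so small that all arithmetic stabilizers are trivial. We take the sets $Q_k$ to avoid $v_0$.

Let $\cS(U)$ be the module of $\cO$-valued algebraic automorphic forms of level $U$ and of the weight of $\Pi_1$, localized at the maximal ideal of $\bar r$. By \cite[Theorem 2.3]{Gu}, each eigenform has a conjugate self-dual Galois representation. It is crystalline above $p$, with the weights of $r_1$. It is unramified at the other hyperspecial places, and compatible with the local correspondence, up to semisimplification, at split places away from $p$. The traces of $g\in G_F$ in these representations define an element $t(g)$ of the Hecke algebra. The same holds when the level is shrunk at $Q_k$. Put $\Lambda=\cO[[X_1,\dots,X_h]]$.

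\begin{stmt}{Lemma 5.1}
For each $k\ge M$ there is a finitely generated $\Lambda/p^k$-module $\cN_k$, with an action of the Hecke algebra of a level shrunk at $Q_k$, such that:
\begin{enumerate}
\item[\rm(a)] $\cN_k/(X_1,\dots,X_h)\simeq\cS(U)/p^k$, compatibly with the operators $t(g)$;
\item[\rm(b)] multiplication by $(n!)^h$ on $\cN_k$ factors through a free $\Lambda/p^k$-module;
\item[\rm(c)] $t(\tau_i\phi_i^j)=t(\phi_i^j)+pX_i\,t(\phi_i^{j+1})$ on $\cN_k$, for all $i$ and $j$.
\end{enumerate}
\end{stmt}

\begin{proof}
At $v\in Q_k$, let $\Delta$ be the quotient of order $p^k$ of the multiplicative group $k(v)^\times$ of the residue field. Let $I_1$ be the kernel of the natural map from the Iwahori subgroup onto $\Delta^n$. In the Iwahori--Matsumoto presentation of the Hecke algebra of $I_1$ (\cite{Vi}), the quadratic relations are
$$
T_s^2=q_vT_{s^2}+\sum_{x\in k(v)^\times}T_{\alpha_s^\vee(x)}T_s .
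$$
Each term of the sum occurs $(q_v-1)/p^k$ times, so the sum vanishes modulo $p^k$. Hence the Hecke algebra modulo $p^k$ is the group algebra of $(\Z\times\Delta)^n\rtimes S_n$.

By the Bernstein presentation (\cite[\S2.2]{ACC}), there are commuting characters $t_1,\dots,t_n$ of the Weil group at $v$, with values in the Hecke algebra, such that $t(\sigma)=\sum_lt_l(\sigma)$ on automorphic forms. Modulo $p^k$, the character $t_l$ is the reciprocity map onto the $l$th factor $\Z\times\Delta$. At $v_i$, put $u_{i,l}=t_l(\phi_i)$ and $\delta_{i,l}=t_l(\tau_i)$.

Let $U_1$ be the level with $I_1$ at each place of $Q_k$. Then $\cS(U_1)$ is free over $\cO[\Delta^{nh}]$. On $\cS(U_1)\otimes\Lambda/p^k$, the commuting operators
$$
\delta_{i,l}\,(1+pX_iu_{i,l})^{-1}
$$
have order dividing $p^k$, so they define a second action of $\Delta^{nh}$. It agrees with the first modulo $p$. By Nakayama's lemma and a comparison of ranks, the module is free over $(\Lambda/p^k)[\Delta^{nh}]$ for the second action too. Its coinvariants $\cN'_k$ for this action are therefore free over $\Lambda/p^k$. The group $S_n^h$ acts on $\cN_k'$, and we let $\cN_k$ be the coinvariants.

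The norm map gives (b). On $\cN_k'$ we have $\delta_{i,l}=1+pX_iu_{i,l}$, which gives (c).

For (a), the trace identifies $\cN'_k/(X_i)$ with the forms modulo $p^k$ of Iwahori level. We must show that the trace to level $U$ identifies their $S_n^h$-coinvariants with $\cS(U)/p^k$. The forms of principal level $v$ are projective over the group ring of $\GL_n(k(v))$. So it suffices to check the corresponding statement for functions on the finite flag variety. As $q_v+1$ is a unit, the image of $T_s-q_v$ consists of the functions with sum zero on each line of type $s$. Any two flags are joined by a chain of such lines. So these images together span the functions with total sum zero, as required.
\end{proof}

We now pass to the limit. Let $L$ be the splitting field of $\bar r$. Let $\Gamma_k$ be the Galois group over $F^+$ of the maximal pro-$p$ extension of $L$ unramified outside $S\cup\{v_0\}\cup Q_k$, and define $\Gamma_0$ in the same way without $Q_k$. The pro-$p$ part of $\Gamma_k$ has a number of generators bounded independently of $k$. So the quotient of $\Gamma_k$ by the $j$th term of its Frattini series has bounded order.

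Fix a non-principal ultrafilter on the indices $k$. Take the limit of these finite quotients along it, and then the inverse limit over $j$. We get a profinite group $\widehat\Gamma$, with a subgroup $\widehat\Gamma_F$ of index two. It receives maps from the decomposition groups at $S$, and contains elements $\phi_i,\tau_i$ with $\phi_i\tau_i=\tau_i\phi_i$. Its quotient by the closed normal subgroup generated by the $\tau_i$ is $\Gamma_0$.

In the same way, the $r^{(k)}$ give a continuous homomorphism $\hat r:\widehat\Gamma\to\cG_n(A)$ and elements $b_i\in\beta A$, for which (a), (b) and (c) of Lemma 4.6 hold exactly.

By Lemma 5.1(a), the $\cN_k$ are quotients of one finite free $\Lambda$-module. So they have a limit $\cN$, finite over $\Lambda$, with $\cN/(X_i)=\cS(U)$. By Lemma 5.1(b), multiplication by $(n!)^h$ lifts to that free module modulo $p^k$, and hence also in the limit. So $\cN[1/p]$ is projective.

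The pseudodeformation rings of a topologically finitely generated group are Noetherian (\cite{Ch}). Hence, modulo a fixed power of the maximal ideal of $\Lambda$, the function $t$ factors through a Frattini quotient whose depth does not depend on $k$. We obtain a continuous, conjugate self-dual pseudocharacter $t$ of $\widehat\Gamma_F$. Its values generate a commutative $\Lambda$-algebra ${\mathbb T}\subset{\rm End}_\Lambda(\cN)$, and it satisfies Lemma 5.1(c).

Map $\Lambda\to A$ by $X_i\mapsto b_i$, and put $\cN_B=\cN\otimes_\Lambda B$. This is a finite projective $B$-module whose fibres at $x_0$ and $x_1$ are both $\cS(U)[1/p]$. Its completion at $x_1$ decomposes according to the eigensystems in that fibre. Let $\cN_1$ be the summand belonging to $r_1$. It is non-zero and free over the completed local ring.

\begin{stmt}{Lemma 5.2}
On $\cN_1$ we have $t(g)={\rm tr}\,\hat r(g)$ for all $g\in\widehat\Gamma_F$.
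\end{stmt}

\begin{proof}
Work modulo a power of $\ker x_1$. Let $R$ be the algebra of endomorphisms generated by $B$ and $\mathbb T$. It is a local Artinian $K$-algebra. As $r_1$ is absolutely irreducible, $t$ is the trace of a continuous, conjugate self-dual deformation $r':\widehat\Gamma_F\to\GL_n(R)$ of $r_1$. We must show that $r'\simeq\hat r$ over $R$.

The matrix $r'(\phi_i)$ has residually distinct eigenvalues and commutes with $r'(\tau_i)$. So Lemma 5.1(c) gives
$$
r'(\tau_i)=1+pb_i\,r'(\phi_i).
$$

Next we show that $r'$ is crystalline above $p$. The image $R^0$ of $\mathbb T$ in $R$ is finite over $\cO$, because the $b_i$ are nilpotent in $R$. Let $\mathcal E$ be the $\cO$-span of $r'(\widehat\Gamma_F)$, and put
$$
\mathcal E_a=\{x\in\mathcal E:\ {\rm tr}(x'x)\in p^aR^0\text{ for all }x'\in\mathcal E\}.
$$
The trace pairing is non-degenerate, so these ideals define the $p$-adic topology on $\mathcal E$. For most $k$, the function $t\bmod p^aR^0$ comes from the Hecke algebra of level $U_1$. So $\mathcal E/\mathcal E_a$ is a quotient of the $\cO$-span of the Galois group in the sum of the representations attached to the eigenforms of that level. Under left multiplication, this span is a lattice in a crystalline representation with weights in a fixed interval. By Liu's theorem (\cite{Li}), a lattice all of whose finite quotients arise in this way is crystalline. So $\mathcal E[1/p]$ is crystalline, and hence so is $r'$.

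The representation $\hat r$ over $R$ has the same two properties, by Lemma 4.6. By induction on the length of $R$, we may assume that $r'=\hat r$ modulo an ideal of length one. Their difference is then a cocycle $z$ with values in $\ad r_1$. Both deformations are conjugate self-dual, so the class of $z$ extends to $\widehat\Gamma$. Since $b_i$ kills the ideal, $r'(\tau_i)=\hat r(\tau_i)$. So $z$ comes from $\Gamma_0$. Both deformations are de Rham, so $z\in H^1_g(F^+,\ad r_1)$.

This group equals $H^1_f(F^+,\ad r_1)$, because $r_1$ is pure at every finite place. By \cite[Theorem A]{Th1}, the latter vanishes for the Galois representation of any regular algebraic, polarizable cuspidal representation, provided it is irreducible on $G_{F_\infty}$. So $z$ is a coboundary and $r'\simeq\hat r$.
\end{proof}

\noindent{\bf End of proof of Proposition D.} Let $\cN'$ be the quotient of $\cN_B$ by the images of all the operators $t(g)-{\rm tr}\,\hat r(g)$. By Lemma 5.2, its completion at $x_1$ has a non-zero free summand. As $B$ is a Noetherian domain, the finite module $\cN'$ is supported on all of ${\rm Spec}\,B$. So its fibre at $x_0$ is non-zero. This means that $r_0^{\rm ss}$ is the Galois representation of an eigenform in $\cS(U)$.

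By base change (\cite{La}) and the description of the discrete spectrum of $\GL(n)$, such a representation is a sum of terms
$$
\sigma\otimes(1\oplus\epsilon^{-1}\oplus\dots\oplus\epsilon^{1-a}).
$$
Here $\sigma$ is a twist of the Galois representation of a cuspidal representation, and it is pure of weight $n-a$ (\cite{Car}). Since $r_0$ is separated, no two of its constituents differ by a twist by $\epsilon$. So every $a$ equals $1$, and $r_0$ is pure.

This proves Proposition D, and with it Theorems C and A. \qed

\section{Proof of Theorem B}

Let $V$ be an irreducible subquotient of $H^i(X_{\overline F},\overline\Q_p)$, let $r>i+1$, and put $W=V^\vee(1-r)$. The Hodge--Tate weights of $W$ are at least $r-1-i$.

We have $H^0(F_v,W)=0$ at every finite place $v$. Above $p$ this follows from the Hodge--Tate weights. Elsewhere it holds because the eigenvalues of geometric Frobenius on $H^i$ have absolute value at most $q_v^i<q_v^{r-1}$, by alterations and the weight spectral sequence. In particular, unramified classes in $H^1(F_v,W)$ are trivial.

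Poitou--Tate duality now identifies $H^2(G_{F,S},V(r))$ with the dual of the group of everywhere locally trivial classes in $H^1(F,W)$. By d\'evissage, it suffices to check that each $W$ that occurs is covered by Theorem A or by (1.2).

In part (a), $V$ is crystalline with weights in $[0,p-2]$, and $p$ is unramified in $F$. So $W$ is potentially diagonalizable. If $V$ were reducible on $G_{F_\infty}$, we would have $V\simeq V\otimes\kappa$ for a non-trivial finite order character $\kappa$ of ${\rm Gal}(F_\infty/F)$. But $\kappa$ is ramified above $p$, so $V\otimes\kappa$ is not crystalline. Hence Theorem A(i) applies when $r>i+2$.

In part (b), write $H^1=H^1(E_{\overline F},\Q_p)$. Then $H^i(E^n_{\overline F},\Q_p(r))$ is a sum of representations $\Sym^kH^1(r')$ with $r'-k\ge r-i$. The case $k=0$ is (1.2). For $k\ge1$, the representation $W=\Sym^kH^1(k+1-r')$ is regular, with weights at least $r'-k-1$. It is irreducible on $G_{F_\infty}$ by Serre's open image theorem. It is potentially diagonalizable because $H^1$ is potentially Barsotti--Tate. If $F$ is totally real, the Weil pairing makes it polarizable and totally odd. So Theorem A applies in the stated ranges.

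Finally, let $F$ be totally real and $V=\Sym^kH^1(r)$ with $r>k+1$. The local groups $H^1_f(F_v,V^\vee(1))$ all vanish, so $H^1_f(F,V)=H^1(G_{F,S},V)$. As $H^0$ and $H^2$ vanish, this space has dimension $\sum_{v\mid\infty}\dim V^{c_v=-1}$. The same number is the order of the pole at $s=k+1-r$ of the archimedean factor of $L(\Sym^kE,s)$. The functional equation holds by \cite[Corollary 2.2]{PT}, and the Euler product converges absolutely at $s=r$. So this number is also the order of vanishing of $L(\Sym^kE,s)$ at $s=k+1-r$. \qed

\end{document}
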